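\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{Circle actions of finite index subgroups of $\Aut(F_n)$}
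\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a free group $F_n$ of rank $n\geq7$, we show that no subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ acts faithfully on the circle by homeomorphisms. In particular, these groups are not virtually left-orderable. More precisely, in any such action every Nielsen automorphism has a nontrivial power that acts trivially. We deduce a description of the finite $\Out(F_n)$-orbits on the set of semiconjugacy classes of actions of $F_n$ on the circle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sect:1}

Let $F_n$ be a free group with basis $X$. Given $x\in X$ and a word $w$ in the remaining letters, the \emph{twist} $T_x(w)\in\Aut(F_n)$ is defined by
$$x\mapsto xw,\qquad z\mapsto z\quad\text{for } z\in X\setminus\{x\}.$$
When $w$ is a single letter this is a Nielsen automorphism, and its image in $\GL_n(\Z)$ is an elementary matrix. Witte \cite{witte} used the relations among elementary matrices to prove that, for $n\geq3$, a subgroup of finite index in $\SL_n(\Z)$ has no faithful action on the circle and no nontrivial orientation preserving action on the line. Deroin--Hurtado \cite{dh} extended this to irreducible lattices of higher rank. This paper settles the corresponding question about faithful actions for automorphism groups of free groups of rank at least seven.

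\begin{theorema}
Let $n\geq7$. No subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ acts faithfully by homeomorphisms on the circle or on the line. In particular, no such subgroup is left-orderable.
\end{theorema}

We obtain this by exhibiting elements of the kernel.

\begin{theoremb}
Let $n\geq7$, let $\Gamma\leq\Aut(F_n)$ have finite index, and let $\Phi:\Gamma\to\Homeo(S^1)$ be a homomorphism. If $x,d_1,d_2,d_3$ are distinct members of a basis of $F_n$, then $T_x(w)\in\ker\Phi$ for all $w$ in a subgroup of finite index in $\langle d_1,d_2,d_3\rangle$.
\end{theoremb}

Some restriction on the rank is needed. A theorem of McCool \cite{mccool} implies that Theorem A fails for $n\leq3$, as we explain in the Appendix. Our argument leaves the ranks $n=4,5,6$ open. It also does not decide whether the image of $\Phi$ must be finite.

For the full group $\Aut(F_n)$ with $n\geq3$, Bridson--Vogtmann \cite{bv} showed that every action on the circle has image of order at most two. Their proof relies on torsion, which is lost on passing to a subgroup of finite index. The earlier results that we know for arbitrary subgroups of finite index all assume differentiability. Baik--Kim--Koberda \cite{bkk} excluded faithful actions of class $C^{1+\mathrm{bv}}$. Property (T), known for $\Aut(F_n)$ when $n\geq4$ \cite{kno,kkn,nitsche}, forces actions of class $C^{1+\alpha}$ with $\alpha>1/2$ to have finite image, by a theorem of Navas \cite{navas}. Witte's proof does not carry over directly, because it uses Heisenberg subgroups, and the solvable subgroups of $\Out(F_n)$ are virtually abelian \cite{alibegovic,bfh}. Moreover, the kernel $\IA_n$ of $\Aut(F_n)\to\GL_n(\Z)$ is residually torsion-free nilpotent, so it does act faithfully on the line.

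Our abelian case resembles the twisting argument of Biswas--Gupta--Mj--Whang \cite{bgmw}. They consider a representation of a surface group into $\SL_2(\mathbb C)$ with finite mapping class group orbit, and compare its values on the loops $\alpha^k\beta$ obtained from $\beta$ by twisting along $\alpha$. Apart from dihedral exceptions, this forces the image of $\alpha$ to be torsion. They treat abelian representations first, and the degenerate cases of the general argument are reduced to these. We study the actions $w\mapsto\Phi(T_x(w))$ of subgroups of $F_n$, whose conjugacy classes are preserved by many twists in the other letters. We work with the intervals on which such an action has no fixed point.

Three ingredients are borrowed. Relation \eqref{eq:fp} below is the one used by Formanek--Procesi \cite{fp} to show that $\Aut(F_n)$ is not linear; we use it in place of the Heisenberg relation. The final step, in which each of finitely many subgroups is shown to be dominated by another, is modeled on \cite{witte}. The abelian case uses a theorem of Boggi--Putman--Salter \cite{bps} on the homology of finite covers.

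It is shown in \cite{bgmw} that a semisimple representation $F_n\to\SL_2(\mathbb C)$ with finite $\Out(F_n)$-orbit has finite image when $n\geq4$. For linear representations of higher dimension, see Landesman--Litt \cite{ll} and Hanany \cite{hanany1}. Theorem B gives a nonlinear counterpart, in which semiconjugacy classes replace points of the character variety.

\begin{theoremc}
Let $n\geq7$. The semiconjugacy class of a homomorphism $\rho:F_n\to\Homeo^+(S^1)$ has finite $\Out(F_n)$-orbit if and only if $\rho(F_n)$ has a finite orbit in $S^1$.
\end{theoremc}

\noindent{\bf Organization of the paper.}
Section \ref{sect:2} collects facts about one-dimensional dynamics and twists, and introduces frames, which index the subgroups used in the proof. Section \ref{sect:3} treats homomorphisms to $\R$ that are preserved by twists up to scale. In Section \ref{sect:4} we apply this, first to find fixed points on the circle and then to compare intervals in the line. Theorems A, B and C are proved in Section \ref{sect:5}, and Section \ref{sect:6} gives two consequences. The Appendix concerns ranks at most three.

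\section{Background}\label{sect:2}

\subsection{Groups of homeomorphisms}\label{sect:2.1}
We refer to \cite{ghys,dnr} for the standard facts used here. Let $H$ be a group of increasing homeomorphisms of $\R$, or of an open interval. We say that $H$ \emph{fills} a nonempty open interval $J$, possibly unbounded, if $H$ preserves $J$ and no point of $J$ is fixed by all of $H$. In that case each orbit in $J$ has the same infimum and supremum as $J$. The intervals filled by $H$ are the components of the complement of its fixed set. Hence they are pairwise disjoint, and any homeomorphism normalizing $H$ permutes them.

\begin{definition}
Suppose that $H$ fills $J$. A \emph{translation character} of $H$ on $J$ is a nonzero homomorphism $\tau:H\to\R$ such that
\begin{equation}\label{eq:sign}
\tau(h)>0\quad\Longleftrightarrow\quad h(p)>p\ \text{ for all }p\in J.
\end{equation}
\end{definition}

Two nonzero homomorphisms to $\R$ that are positive on the same elements are proportional. So a translation character is unique up to a positive factor.

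\begin{lemma}\label{lem:line}
Let $H_1,H_2$ be commuting groups of increasing homeomorphisms of an open interval $J$. Suppose that $H_1$ is finitely generated and fills $J$. Then one of the following holds.
\begin{enumerate}
\item Some orbit of $H_1$ is closed and discrete in $J$.
\item There are a nonempty closed set $\Lambda\subset J$, invariant under $H_1$ and $H_2$, and a homomorphism $\tau:H_2\to\R$ satisfying \eqref{eq:sign} whose kernel fixes $\Lambda$ pointwise.
\end{enumerate}
If $H_2$ also fills $J$, then $H_1$ or $H_2$ has a translation character on $J$.
\end{lemma}

\begin{proof}
Suppose that (1) fails. Since $H_1$ is finitely generated, there is then a nonempty closed invariant set $\Lambda$ that is contained in every nonempty closed $H_1$-invariant set \cite[Section 3.5]{dnr}. This set is unique, so $H_2$ preserves it. The fixed set of any $h\in H_2$ is closed and $H_1$-invariant. Thus $h$ either fixes $\Lambda$ pointwise, or moves every point of $J$ to the right, or moves every point to the left. This trichotomy defines an Archimedean bi-invariant order on the quotient of $H_2$ by the pointwise stabilizer of $\Lambda$. By H\"older's theorem, this ordered group embeds in $\R$, which gives (2).

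In case (1), the orbit is order isomorphic to $\Z$, and the amount by which an element shifts it is a translation character of $H_1$. In case (2), if $H_2$ fills $J$, then $\tau\neq0$.
\end{proof}

We write $\rot$ for the rotation number, with values in $\R/\Z$. It is a homomorphism on any subgroup of $\Homeo^+(S^1)$ with a finite orbit, and its kernel there fixes that orbit pointwise.

\begin{lemma}\label{lem:circle}
Let $H_1,H_2$ be commuting subgroups of $\Homeo^+(S^1)$. Suppose that $H_1$ is finitely generated and has no finite orbit. Then $\rot$ is a homomorphism on $H_2$, and its kernel fixes pointwise a nonempty closed set $\Lambda$ that is invariant under $H_1$ and $H_2$.
\end{lemma}

\begin{proof}
Let $\widetilde H_i$ be the group of all lifts to $\R$ of elements of $H_i$. These two groups commute: the commutator of a pair of lifts is a translation by an integer, and this integer is zero because translation numbers are invariant under conjugation. A closed discrete orbit of $\widetilde H_1$ would project to a finite orbit of $H_1$. So case (2) of Lemma \ref{lem:line} holds. Normalize $\tau$ to be $1$ on the unit translation. Then \eqref{eq:sign} shows that $\tau$ is the translation number, and the lemma follows by projecting to $S^1$.
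\end{proof}

We shall also use the following observation.

\begin{quotation}
$(*)$ If a subgroup of $\Homeo^+(S^1)$ fixes a point $p$ and preserves a nonempty closed set $\Lambda$, then it fixes a point of $\Lambda$, namely the first one at or after $p$.
\end{quotation}

\subsection{Twists}\label{sect:2.2}
Let $F$ be a free group with a finite basis $Z$. For $s\in Z^{\pm1}$ and $w$ in the subgroup generated by the other letters, $T_s(w)$ sends $s$ to $sw$ and fixes the other letters. Thus $T_{z^{-1}}(w)$ sends $z$ to $w^{-1}z$. We compose automorphisms as functions, so that $w\mapsto T_s(w)$ is a homomorphism. The notation depends on the basis, which will be specified when necessary.

Let $z\in Z$, let $u=s_1\cdots s_k$ be a word in $Z^{\pm1}$, and put $g_j=s_1\cdots s_j$. Induction on $k$ gives
\begin{equation}\label{eq:twist}
T_z(w)(u)=v_1\cdots v_k\,u,\qquad
v_j=\begin{cases}
g_jwg_j^{-1}&\text{if }s_j=z,\\
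g_{j-1}w^{-1}g_{j-1}^{-1}&\text{if }s_j=z^{-1},\\
1&\text{otherwise.}
\end{cases}
\end{equation}

A \emph{level} is a subgroup $K\leq F$ of finite index that is mapped into itself by every endomorphism of $F$. Given a level, we write $A_K=A\cap K$ for $A\leq F$, and we denote by $N$ the exponent of $F/K$.

\begin{lemma}\label{lem:level}
Let $\Gamma$ be a normal subgroup of finite index in $\Aut(F)$. There is a level $K$ such that, for every basis, all twists $T_s(w)$ with $w\in K$ lie in $\Gamma$.
\end{lemma}

\begin{proof}
Take the intersection of the kernels of all homomorphisms $F\to\Aut(F)/\Gamma$. Each map $w\mapsto T_s(w)\Gamma$ extends to such a homomorphism by sending $s$ to the identity.
\end{proof}

\subsection{Homology of finite covers}\label{sect:2.3}

\begin{theorem}[Boggi--Putman--Salter \cite{bps}]\label{thm:bps}
Let $\widetilde S\to S$ be a finite branched cover of closed oriented surfaces. Then $H_1(\widetilde S;\mathbb Q)$ is spanned by the classes of loops each of which projects into a three-holed sphere embedded in the complement of the branch points in $S$.
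\end{theorem}

The following consequence is also noted in \cite{nielsenorbits}, where it is generalized to arbitrary finite dimensional orthogonal coefficients.

\begin{corollary}\label{cor:bps}
Let $D$ be a free group of rank three and $R$ a normal subgroup of finite index. A homomorphism $R\to\R$ that vanishes on $R\cap E$ for every free factor $E\leq D$ of rank two is zero.
\end{corollary}

\begin{proof}
Identify $D$ with the fundamental group of a four-punctured sphere, and fill in the punctures of the cover corresponding to $R$. By Theorem \ref{thm:bps}, $H_1(R;\mathbb Q)$ is spanned by loops around punctures and by loops lying over embedded three-holed spheres. The former represent powers of primitive elements of $D$. As for the latter, one of the three discs complementary to a three-holed sphere contains two punctures. So the three-holed sphere misses an arc joining two punctures, and the complement of this arc carries a free factor of rank two.
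\end{proof}

\subsection{Frames}\label{sect:2.4}
From now until the end of Section \ref{sect:5.1}, $F$ has rank seven. Fix a level $K$.

\begin{definition}
A \emph{frame} is an ordered basis $\ell=(b_1,b_2,d_1,d_2,d_3,x,y)$ of $F$. We associate with it the subgroups
$$B=\langle b_1,b_2\rangle,\qquad D=\langle d_1,d_2,d_3\rangle,\qquad
Q_0=\langle gB_Kg^{-1}\mid g\in D\rangle,\qquad Q=Q_0D_K.$$
The \emph{sides} of $\ell$ are $x^{\pm1}$ and $y^{\pm1}$. Its \emph{twist groups} are the four groups $T_s(Q)$, where $s$ is a side. They commute with one another, and we denote their product by $P_\ell$.
\end{definition}

The group $Q$ lies in $K$. It is finitely generated, being generated by $D_K$ and the groups $gB_Kg^{-1}$ with $g$ in a transversal of $D_K$ in $D$. For $\gamma\in\Aut(F)$ we have $\gamma P_\ell\gamma^{-1}=P_{\gamma(\ell)}$.

Next we introduce the twists that act on $Q$. Let $e=(e_1,e_2,e_3)$ be an ordered basis of $D$. Using the basis $(b_1,b_2,e_1,e_2,e_3,x,y)$ of $F$, put
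$$U_e=T_{e_3}(\langle e_1,e_2\rangle_K).$$
For a set $\Ecal$ of ordered bases of $D$, let
$$M(\Ecal)=T_{d_1}(B_K)\cup T_{d_2}(B_K)\cup\bigcup_{e\in\Ecal}U_e.$$
We write $M$ for this set when $\Ecal$ consists of all ordered bases of $D$.

\begin{lemma}\label{lem:M}
Every $m\in M$ preserves $Q$, and $mT_s(q)m^{-1}=T_s(m(q))$ for every side $s$ and every $q\in Q$. If $m\in T_{d_i}(B_K)$, then $m$ acts trivially on the image of $Q_0$ in the abelianization of $Q$.
\end{lemma}

\begin{proof}
An element of $U_e$ preserves $D$ and $D_K$ and fixes $B$, so it preserves $Q$. Let $m\in T_{d_i}(B_K)$. By \eqref{eq:twist}, $m(g)\in Q_0g$ for all $g\in D$. Hence $m(D_K)\subset Q$, and $m(gvg^{-1})$ is a $Q_0$-conjugate of $gvg^{-1}$ for $v\in B_K$. The same applies to $m^{-1}$. The conjugation formula holds because $m$ fixes $x$ and $y$ and preserves $\langle B,D\rangle$.
\end{proof}

Finally, let $s$ be a side, and let $r\in\{x,y\}$ be the letter with $s\neq r^{\pm1}$. Put $\theta=T_s(r)$. For $j\geq0$, define homomorphisms $Q\to\Aut(F)$ by
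\begin{equation}\label{eq:ac}
a_j(q)=\theta^jT_r(q)\theta^{-j},\qquad
c_j(q)=\theta^jT_s(q)\theta^{-j},\qquad
a'(q)=T_{r^{-1}}(q).
\end{equation}
The groups $a_j(Q)$ and $c_j(Q)$ are twist groups of the frame $\theta^j(\ell)$, so they commute.

\begin{lemma}\label{lem:rel}
The automorphism $\theta$ commutes with every element of $M$ and with $c_0(q)a_0(q)a'(q)$ for every $q\in Q$. Moreover,
\begin{equation}\label{eq:fp}
a_j(q)=a_{j+1}(q)\,c_{j+1}(q)\qquad(q\in Q,\ j\geq0).
\end{equation}
\end{lemma}

\begin{proof}
The elements of $M$ and $\theta$ act on the complementary factors $\langle B,D\rangle$ and $\langle x,y\rangle$ respectively, so they commute. The automorphism $c_0(q)a_0(q)a'(q)$ sends $(s,r)$ to $(sq,q^{-1}rq)$. Its composite with $\theta$, in either order, sends $(s,r)$ to $(srq,q^{-1}rq)$. The automorphism $a_0(q)c_0(q)$ sends $r$ to $rq$ and fixes $sr^{-1}=\theta^{-1}(s)$. Hence $\theta a_0(q)c_0(q)\theta^{-1}=a_0(q)$, and conjugating by $\theta^j$ gives \eqref{eq:fp}.
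\end{proof}

We call a homomorphism $h:Q\to\Aut(F)$ \emph{equivariant} if $mh(q)m^{-1}=h(m(q))$ for all $m\in M$ and $q\in Q$. By Lemmas \ref{lem:M} and \ref{lem:rel}, all the homomorphisms \eqref{eq:ac} are equivariant.

\section{Abelian representations}\label{sect:3}

Fix a level $K$ and a frame. We call a set $\Ecal$ of ordered bases of $D$ \emph{sufficient} if zero is the only homomorphism $D_K\to\R$ that is invariant under $U_e$ for all $e\in\Ecal$. This condition depends only on $D$ and $K$, and not on the rest of the frame. This section proves the following.

\begin{proposition}\label{prop:abelian}
\begin{enumerate}
\item There is a finite nonempty sufficient set.
\item Let $\Ecal$ be sufficient, and let $\tau:Q\to\R$ be a homomorphism such that $\tau\circ m$ is a multiple of $\tau$ for every $m\in M(\Ecal)$. Then $\tau=0$.
\end{enumerate}
\end{proposition}

For a homomorphism $\tau$ defined on all of $F$, invariance under $T_z(w)$ reads $\tau(zw)=\tau(z)$, so that $\tau(w)=0$. This is the argument of \cite[Lemma 3.2]{bgmw}. On a finite cover, the twist inserts a conjugate of $w$ at every lift of $z$, and these contributions have to be separated. We do not claim novelty for this homological step. Related vanishing results appear in \cite{bridson,fh,hanany2}, and we include proofs because we need to know exactly which twists are used.

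\begin{lemma}\label{lem:potential}
Let $Z$ be a basis of $F$, let $z\in Z_0\subset Z$, let $A=\langle Z_0\rangle$, and let $w\in\langle Z\setminus\{z\}\rangle$. Let $\tau$ be a real valued homomorphism on a subgroup of $F$ containing $A_K$ and all $gwg^{-1}$ with $g\in A$. Define $f:A/A_K\to\R$ by $f(g)=\tau(gwg^{-1})$. Suppose that $\tau(T_z(w)(u))=\tau(u)$ for all $u\in A_K$. Then there is a function $\alpha:A/A_K\to\R$ with
$$f(g)=\alpha(g)-\alpha(gz^{-1}),\qquad \alpha(gz')=\alpha(g)\quad\text{for }z'\in Z_0\setminus\{z\}.$$
Moreover, if $\sum_g f(g)\alpha(g)=0$, then $f=0$.
\end{lemma}

\begin{proof}
In the Cayley graph of the finite group $A/A_K$ with respect to $Z_0$, give the $z$-edge from $g$ to $gz$ the weight $f(gz)$, and give all other edges the weight zero. By \eqref{eq:twist}, the signed sum of the weights along the loop defined by $u\in A_K$ equals $\tau(T_z(w)(u))-\tau(u)=0$. So the weights form the coboundary of a function $\alpha$. The last assertion follows from
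$$\sum_g f(g)\alpha(g)=\frac12\sum_g\bigl(\alpha(g)-\alpha(gz^{-1})\bigr)^2=\frac12\sum_g f(g)^2.\qedhere$$
\end{proof}

\noindent{\bf Case 1: Twists on two letters.}

\begin{lemma}\label{lem:two}
Suppose that the hypotheses of Lemma \ref{lem:potential} hold, with the same $w$ and $\tau$, for two distinct letters $z,z'\in Z_0$. Then $\tau(gwg^{-1})=0$ for all $g\in A$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\alpha'$ be the functions obtained for $z$ and $z'$. Since $\alpha$ is invariant under right multiplication by $z'$,
$$\sum_g f(g)\alpha(g)=\sum_g\bigl(\alpha'(g)-\alpha'(gz'^{-1})\bigr)\alpha(g)=0.\qedhere$$
\end{proof}

\noindent{\bf Case 2: All twists in rank three.}

\begin{lemma}\label{lem:three}
The set of all ordered bases of $D$ is sufficient.
\end{lemma}

\begin{proof}
Let $\tau:D_K\to\R$ be invariant under every $U_e$. Any primitive element $v$ of $D$ belongs to a basis $(v,z,z')$ of $D$, and $\tau$ is invariant under $T_z(v^N)$ and $T_{z'}(v^N)$. So $\tau(v^N)=0$ by Lemma \ref{lem:two}.

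Let $(e_1,e_2,e_3)$ be a basis of $D$, and let $E=\langle e_1,e_2\rangle$. For $g\in D$, consider the homomorphism
$$\sigma_g:E_K\to\R,\qquad \sigma_g(w)=\sum_{h\in E/E_K}\tau(ghwh^{-1}g^{-1}).$$
It is invariant under conjugation by $E$. As $E_K$ has finite index, $\sigma_g$ extends to a homomorphism $E\to\R$. By the previous paragraph, it vanishes on $e_1^N$ and $e_2^N$. Hence $\sigma_g=0$.

Now fix $w\in E_K$ and apply Lemma \ref{lem:potential} with $Z_0=\{e_1,e_2,e_3\}$ and $z=e_3$. We have just shown that $f$ sums to zero over each left coset of $E/E_K$ in $D/D_K$, and $\alpha$ is constant on these cosets. Hence $f=0$, and in particular $\tau(w)=0$. Thus $\tau$ vanishes on $E_K$ for every free factor $E\leq D$ of rank two. Corollary \ref{cor:bps} gives $\tau=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abelian}]
Part (1) follows from Lemma \ref{lem:three}, since $\Hom(D_K,\R)$ is finite dimensional.

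For (2), suppose first that $\tau$ is nonzero on $Q_0$. If $m\in T_{d_i}(B_K)$ with $i=1,2$, then $\tau\circ m$ and $\tau$ agree on $Q_0$ by Lemma \ref{lem:M}. Being proportional, they are equal. Lemma \ref{lem:two}, with $A=D$ and $w\in B_K$, then shows that $\tau$ vanishes on $Q_0$, a contradiction. So $\tau$ vanishes on $Q_0$.

Next let $m=T_{e_3}(w)\in U_e$. By \eqref{eq:twist}, $m-1$ maps $H_1(D_K;\R)$ into the span of the classes of $gwg^{-1}$ with $g\in D$. Each of these classes is fixed by $m$, because $m(w)=w$ and $m(g)\in D_Kg$. So $m$ acts unipotently on $H_1(D_K;\R)$. It follows that the restriction of $\tau$ to $D_K$ is invariant under $U_e$ for every $e\in\Ecal$, and it vanishes because $\Ecal$ is sufficient. As $Q=Q_0D_K$, we conclude that $\tau=0$.
\end{proof}

\section{Analysis of twists}\label{sect:4}

In this section $\Gamma$ is a normal subgroup of finite index in $\Aut(F)$, acting on $S^1$ by orientation preserving homeomorphisms. We use relation \eqref{eq:fp} twice: first on the whole circle, and then on an interval filled by a twist group.

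\subsection{Fixed points on the circle}

\begin{proposition}\label{prop:fixed}
There is a level $K$ as in Lemma \ref{lem:level} such that, for every frame $\ell$, the group $P_\ell$ fixes a point of $S^1$.
\end{proposition}

We begin with any level $K$ given by Lemma \ref{lem:level}, and with any frame. Then $M\subset\Gamma$. The largest abelian quotient of $Q$ on which $M$ acts trivially is finitely generated, and it has no nonzero homomorphism to $\R$ by Proposition \ref{prop:abelian}. So it is finite. Its order $\nu$ does not depend on the frame, since $\Aut(F)$ preserves $K$ and permutes the frames transitively.

\begin{lemma}\label{lem:finiteorbit}
Let $h_1,h_2:Q\to\Gamma$ be equivariant homomorphisms with commuting images, and let $h(q)=h_1(q)h_2(q)$. If $h_1(Q)$ has no finite orbit in $S^1$, then $h_2(Q)$ has a finite orbit and $h(Q)$ has none.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:circle}, $\rot\circ h_2$ is a homomorphism. It is $M$-invariant, so its kernel $Q_1$ has finite index in $Q$. The group $h_2(Q_1)$ fixes pointwise the set $\Lambda$ of that lemma. In particular, $h_2(Q)$ has a finite orbit.

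Suppose that $h(Q)$ has a finite orbit. Then $h(Q_2)$ has a fixed point for some subgroup $Q_2\leq Q_1$ of finite index. By $(*)$ it fixes a point of $\Lambda$. This point is fixed by $h_1(Q_2)$, so its $h_1(Q)$-orbit is finite, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Let $s$ be a side, and use the notation \eqref{eq:ac}. All these homomorphisms take values in $\Gamma$, and $\theta^N=T_s(r^N)\in\Gamma$.

Suppose that $c_0(Q)$ has no finite orbit. Then neither has its conjugate $c_N(Q)$. By \eqref{eq:fp} and Lemma \ref{lem:finiteorbit}, the groups $a_{N-1}(Q),a_{N-2}(Q),\dots,a_0(Q)$ in turn have no finite orbit. But $a_0(Q)$ commutes with $c_0(Q)$, so it has a finite orbit by the same lemma. This contradiction shows that every twist group $T_s(Q)$ has a finite orbit.

It follows that $q\mapsto\rot T_s(q)$ is an $M$-invariant homomorphism on $Q$. It therefore vanishes on $[Q,Q]Q^\nu$, and so $T_s([Q,Q]Q^\nu)$ has a fixed point.

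Consider the smaller level $K_1=[K,K]K^\nu$. A retraction of $F$ onto a free factor $A$ maps $K$ into $A_K$, so $A_{K_1}\subset[A_K,A_K]A_K^\nu$. Taking $A=B$ and $A=D$, we see that the group $Q$ defined using $K_1$ lies in the subgroup $[Q,Q]Q^\nu$ of the one defined using $K$. Thus, at level $K_1$, every twist group of every frame has a fixed point. The four twist groups of a frame commute, so they have a common fixed point by repeated use of $(*)$.
\end{proof}

\subsection{Displacement of intervals}
From now on $K$ is a level given by Proposition \ref{prop:fixed}. If $\gamma\in\Gamma$ fixes a point of $S^1$, let $\widehat\gamma$ be the unique lift of its action to $\R$ that has a fixed point. We shall use two immediate properties of these lifts:
\begin{itemize}
\item the map $\gamma\mapsto\widehat\gamma$ is a homomorphism on each $P_\ell$;
\item if $\gamma$ and $\delta$ both have fixed points, then $\widehat{\gamma\delta\gamma^{-1}}=\widehat\gamma\,\widehat\delta\,\widehat\gamma^{-1}$.
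\end{itemize}
A twist $T_s(w)$ in which $w\in K$ involves at most three basis letters belongs to a twist group of a frame having those letters among $d_1,d_2,d_3$. So its lift is defined. This applies to the elements of $M$ and to $\theta^N$.

Fix a frame and a sufficient set $\Ecal$. Call a homomorphism $h:Q\to\Homeo^+(\R)$ \emph{equivariant} if $\widehat m\,h(q)\,\widehat m^{-1}=h(m(q))$ for all $m\in M$ and $q\in Q$.

\begin{lemma}\label{lem:product}
Let $h_1,h_2:Q\to\Homeo^+(\R)$ be equivariant homomorphisms with commuting images, and let $h(q)=h_1(q)h_2(q)$.
\begin{enumerate}
\item Let $J$ be an open interval preserved by $h_1(Q)$, by $h_2(Q)$, and by $\widehat m$ for all $m\in M(\Ecal)$. If one of $h_1(Q)$, $h_2(Q)$ fills $J$, then the other does not, and $h(Q)$ fills $J$.
\item Let $p\in\R$ be fixed by $h(Q)$ and by $\widehat m$ for all $m\in M(\Ecal)$. Then $p$ is fixed by $h_1(Q)$ and by $h_2(Q)$.
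\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that both groups fill $J$. By Lemma \ref{lem:line}, one of them, $h_i(Q)$, has a translation character $\tau$ on $J$. For $m\in M(\Ecal)$, conjugation by $\widehat m$ carries $\tau$ to another translation character. Hence $\tau\circ h_i\circ m$ is a multiple of the nonzero homomorphism $\tau\circ h_i$. This contradicts Proposition \ref{prop:abelian}.

So if, say, $h_1(Q)$ fills $J$, then $h_2(Q)$ fixes some $p\in J$. The orbit $h(Q)p=h_1(Q)p$ has the same infimum and supremum as $J$, so $h(Q)$ fills $J$.

(2) We have $h_1(q)p=h_2(q)^{-1}p$ for all $q$, so the two groups have the same orbit through $p$. If this orbit is not $\{p\}$, then both groups fill the open interval $I$ between its infimum and supremum. Each $\widehat m$ with $m\in M(\Ecal)$ normalizes $h_1(Q)$ and fixes $p\in I$, so it preserves $I$. This contradicts (1).
\end{proof}

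The next proposition is our substitute for the Heisenberg relation in \cite{witte}.

\begin{proposition}\label{prop:displace}
Let $s$ be a side, let $r\in\{x,y\}$ be the other letter, and let $J$ be an interval filled by the lift of $T_s(Q)$. Then there is an element
\begin{equation}\label{eq:list}
\gamma\in M(\Ecal)\cup T_r(Q)\cup T_{r^{-1}}(Q)\cup\{T_s(r^N)\}
\end{equation}
such that $\widehat\gamma J\cap J=\emptyset$.
\end{proposition}

\begin{proof}
In this proof $a_j$, $c_j$ and $a'$ denote the lifts to $\R$ of the homomorphisms \eqref{eq:ac}, and $t$ denotes the lift of $\theta^N=T_s(r^N)$. The lifted homomorphisms are equivariant. Relation \eqref{eq:fp} still holds, since it is a relation within $P_{\theta^{j+1}(\ell)}$, where $\ell$ is our frame. By the conjugation property of lifts, $c_N(q)=tc_0(q)t^{-1}$, and $t$ commutes with $c_0(q)a_0(q)a'(q)$.

Suppose that $\widehat\gamma J$ meets $J$ for every $\gamma$ in \eqref{eq:list}. The lifts of the elements of $M(\Ecal)$ normalize $c_0(Q)$, and the groups $a_0(Q)$ and $a'(Q)$ centralize it. So all of them preserve $J$.

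We first show that $t$ preserves $J$. Applying Lemma \ref{lem:product}(1) twice, we see that the image of $q\mapsto c_0(q)a_0(q)a'(q)$ fills $J$. Since $t$ centralizes this image and $tJ$ meets $J$, we have $tJ=J$. Consequently
\begin{equation}\label{eq:cN}
c_N(Q)=t\,c_0(Q)\,t^{-1}\quad\text{fills }J.
\end{equation}

On the other hand, we claim that for every $j\geq0$ the group $a_j(Q)$ preserves $J$ without filling it, and that $c_{j+1}(Q)$ does not fill $J$. The group $a_0(Q)$ does not fill $J$, by Lemma \ref{lem:product}(1) applied to $c_0$ and $a_0$. Suppose that $a_j(Q)$ preserves $J$ without filling it. Each finite endpoint of $J$ is fixed by $a_j(Q)$ and by the lifts of $M(\Ecal)$. By \eqref{eq:fp} and Lemma \ref{lem:product}(2), it is also fixed by $a_{j+1}(Q)$ and $c_{j+1}(Q)$. So these two groups preserve $J$. If either of them filled $J$, then so would $a_j(Q)$, by \eqref{eq:fp} and Lemma \ref{lem:product}(1). This proves the claim by induction. The case $j=N-1$ contradicts \e￼qref{eq:cN}.
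\end{proof}

\section{Proof of the main results}\label{sect:5}

Proposition \ref{prop:displace} says that each interval filled by a twist group is displaced by an element of some twist group. To reach a contradiction, we need a finite family of twist groups that contains all of its own displacing elements. We construct this family in Section \ref{sect:5.1}, and then deduce the three theorems.

\subsection{A finite closed family}\label{sect:5.1}
Keep $\Gamma$ and $K$ as in Proposition \ref{prop:fixed}, and fix a basis $X$ of $F$. For each three-element subset $Y\subset X$, use Proposition \ref{prop:abelian}(1) to choose a finite nonempty sufficient set $\Ecal(Y)$ of ordered bases of $\langle Y\rangle$. Let $\Lcal$ be the finite set of frames $(b_1,b_2,d_1,d_2,d_3,x,y)$ such that, for some $Y$,
$$X=Y\sqcup\{d_1,d_2,d_3,x\}\qquad\text{and}\qquad(b_1,b_2,y)\in\Ecal(Y).$$

\begin{lemma}\label{lem:closed}
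Let $\ell\in\Lcal$, let $s$ be a side of $\ell$, and let $\Ecal=\Ecal(\{d_1,d_2,d_3\})$. Every element of \eqref{eq:list} belongs to a twist group of a frame in $\Lcal$.
\end{lemma}

\begin{proof}
Write $Y=\{z_1,z_2,z_3\}$, so that $\langle b_1,b_2,y\rangle=\langle Y\rangle$. For any $z\in X\setminus Y$ there is a frame in $\Lcal$ of the form $(\,\cdot\,,\,\cdot\,,z_1,z_2,z_3,z,\,\cdot\,)$. Its twist groups contain the twists
\begin{equation}\label{eq:coord}
T_{z^{\pm1}}(w),\qquad w\in\langle Y\rangle_K,
\end{equation}
taken with respect to $X$. We now go through the list \eqref{eq:list}.
\begin{enumerate}
\item The groups $T_r(Q)$ and $T_{r^{-1}}(Q)$ are twist groups of $\ell$ itself.
\item The elements of $T_{d_i}(B_K)$ are of the form \eqref{eq:coord}, with $z=d_i$.
\item For $e\in\Ecal$, the frame $(e_1,e_2,z_1,z_2,z_3,x,e_3)$ belongs to $\Lcal$. Its twist group with side $e_3$ contains $U_e$.
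\item If $s=x^{\pm1}$, then $T_s(y^N)$ is of the form \eqref{eq:coord}, with $z=x$.
\item If $s=y^{\pm1}$, then $T_s(x^N)$ lies in the twist group with side $s$ of the frame $(b_1,b_2,d_1,d_2,x,d_3,y)\in\Lcal$.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{prop:trivial}
Every twist group of every frame in $\Lcal$ acts trivially on $S^1$.
\end{proposition}

\begin{proof}
Suppose not, and choose $p\in\R$ that is moved by the lift of one of these finitely many groups. Among those whose lifts move $p$, choose a group $H$ for which $\sup\widehat Hp\in\R\cup\{+\infty\}$ is largest. Let $J$ be the interval containing $p$ that is filled by $\widehat H$, so that $\sup J=\sup\widehat Hp$.

By Proposition \ref{prop:displace} and Lemma \ref{lem:closed}, some twist group $H'$ of a frame in $\Lcal$ contains an element $\gamma$ with $\widehat\gamma J\cap J=\emptyset$. Replacing $\gamma$ by its inverse if necessary, we may assume that $\widehat\gamma J$ lies to the right of $J$. Then
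$$\sup\widehat{H'}p\ \geq\ \widehat\gamma(p)\ >\ \sup J\ =\ \sup\widehat Hp,$$
contrary to the choice of $H$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}
Choose a set $X$ of seven letters of the given basis, including $x,d_1,d_2,d_3$. Let $F=\langle X\rangle$, and embed $\Aut(F)$ in $\Aut(F_n)$ by fixing the remaining letters. The group $\Gamma\cap\Aut(F)$ contains a normal subgroup of finite index in $\Aut(F)$ that preserves the orientation of $S^1$. Apply Propositions \ref{prop:fixed} and \ref{prop:trivial} to this subgroup. By \eqref{eq:coord}, the twists $T_x(w)$ with $w\in\langle d_1,d_2,d_3\rangle_K$ belong to a twist group of a frame in $\Lcal$. Hence they lie in $\ker\Phi$.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}
An action of a subgroup of finite index in $\Out(F_n)$ pulls back to an action of a subgroup of finite index in $\Aut(F_n)$. A Nielsen automorphism has infinite order in $\GL_n(\Z)$, and therefore in both $\Aut(F_n)$ and $\Out(F_n)$. So Theorem B rules out faithful actions on the circle. An action on the line extends to its one-point compactification, so it cannot be faithful either. The last assertion follows because every countable left-orderable group acts faithfully on the line \cite{ghys}.
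\end{proof}

\subsection{Proof of Theorem C}

We use the following standard facts \cite[Sections 5 and 6]{ghys}. The semiconjugacy class of an action with a finite orbit is determined by its rotation number homomorphism, which has finite image. An action with no finite orbit is semiconjugate to a minimal action, and semiconjugate minimal actions are conjugate in $\Homeo^+(S^1)$. A minimal action is either conjugate to an action by rotations, or its centralizer in $\Homeo^+(S^1)$ is a finite cyclic group acting freely.

\begin{proof}
If $\rho(F_n)$ has a finite orbit, then its class has finite $\Out(F_n)$-orbit, because there are only finitely many homomorphisms from $F_n$ to a given finite cyclic group.

Conversely, suppose that the class of $\rho$ has finite orbit but that $\rho(F_n)$ has no finite orbit in $S^1$. We may assume that $\rho$ is minimal. We shall obtain a contradiction by showing that $\rho(F_n)$ is finite.

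Suppose first that $\rho$ is an action by rotations. For distinct basis letters $x$ and $d$, the numbers $\rot\rho(xd^k)=\rot\rho(x)+k\rot\rho(d)$ take finitely many values as $k$ ranges over $\Z$. So each $\rho(d)$ has finite order, and $\rho(F_n)$ is finite.

Otherwise, let $C$ be the finite centralizer of $\rho(F_n)$, and let $\overline\rho$ be the induced action on the circle $S^1/C$. Let $\Gamma\leq\Aut(F_n)$ be the stabilizer of the class of $\rho$; it has finite index. For each $\gamma\in\Gamma$ there is $g_\gamma\in\Homeo^+(S^1)$ with $g_\gamma\rho(u)g_\gamma^{-1}=\rho(\gamma(u))$ for all $u\in F_n$. This homeomorphism normalizes $C$ and is unique modulo $C$. We therefore obtain a homomorphism $\Phi:\Gamma\to\Homeo^+(S^1/C)$ with
$$\Phi(\gamma)\,\overline\rho(u)\,\Phi(\gamma)^{-1}=\overline\rho(\gamma(u)).$$
If $T_x(w)\in\ker\Phi$, then $\overline\rho(xw)=\overline\rho(x)$, and so $\rho(w)\in C$. By Theorem B, the images under $\rho$ of any three basis letters thus generate a finite group. Finite subgroups of $\Homeo^+(S^1)$ are cyclic. Hence the images of the basis letters commute and have finite order, and $\rho(F_n)$ is finite.
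\end{proof}

\section{Applications}\label{sect:6}

Theorem B also applies to automorphism groups of free products.

\begin{corollary}
For any group $G$, no subgroup of finite index in $\Aut(G*F_7)$ or $\Out(G*F_7)$ acts faithfully on the circle.
\end{corollary}

\begin{proof}
The group $\Aut(F_7)$ maps to both groups by fixing $G$. Nielsen automorphisms have images of infinite order, as one sees on the abelianization of $G*F_7$. Pull the action back and apply Theorem B.
\end{proof}

For subgroups that contain $\IA_n$, such as the kernels of the maps $\Aut(F_n)\to\GL_n(\Z/k\Z)$, we can determine all actions on the line.

\begin{corollary}
Let $n\geq7$, and let $\Gamma\leq\Aut(F_n)$ be a subgroup of finite index containing $\IA_n$. Every homomorphism $\Gamma\to\Homeo^+(\R)$ is trivial.
\end{corollary}

\begin{proof}
By Magnus \cite{magnus}, $\IA_n$ is generated by the elements $T_x([y,z])$ and $T_x(y)T_{x^{-1}}(y)$, where $x,y,z$ are distinct basis letters. The two factors in the second type of generator commute. So, by Theorem B, each generator has an image of finite order. As $\Homeo^+(\R)$ is torsion-free, the homomorphism factors through a subgroup of finite index in $\GL_n(\Z)$. It is then trivial by Witte's theorem \cite{witte}.
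\end{proof}

\appendix

\section{Case of rank at most three}

\begin{proposition}
For $n\leq3$, the groups $\Aut(F_n)$ and $\Out(F_n)$ have left-orderable subgroups of finite index. These subgroups act faithfully on the line and on the circle.
\end{proposition}

\begin{proof}
For $n=1$ both groups are finite. The group $\Out(F_2)\cong\GL_2(\Z)$ is virtually free. McCool \cite{mccool} proved that $\Out(F_3)$ has a subgroup of finite index that is residually torsion-free nilpotent. Thus for $n=2,3$ the group $\Out(F_n)$ has a left-orderable subgroup of finite index. Its preimage in $\Aut(F_n)$ is an extension of it by $F_n$, and so is left-orderable as well. Countable left-orderable groups act faithfully on the line, and hence on the circle.
\end{proof}

\end{document}
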